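\documentclass[12pt,a4paper]{amsart}
\usepackage[left=3cm,right=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage{hyperref}

\title{Negatively curved four-manifolds with Kazhdan fundamental group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}

\newcommand{\R}{\mathbf R}
\newcommand{\E}{\mathbf E}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Rm}{\operatorname{Rm}}

\begin{document}

\begin{abstract}
We construct a compact Riemannian $4$-manifold of negative sectional curvature, with strictly convex boundary, whose fundamental group is infinite and has Kazhdan's property~(T). The dimension is optimal; the examples coming from lattices start in dimension~$8$. It follows that in every dimension $n\geq 4$, some closed negatively curved Riemannian manifold has an infinite quasi-convex Kazhdan subgroup in its fundamental group.
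\end{abstract}
\maketitle

\section{Kazhdan groups and negatively curved manifolds}

Infinite hyperbolic groups with property~(T) are plentiful, but very few of them are known to be fundamental groups of negatively curved Riemannian manifolds. The situation may be summarized as follows.
\begin{itemize}
\item Torsion-free cocompact lattices in $\mathrm{Sp}(n,1)$, $n\geq 2$, and in $F_4^{-20}$ provide examples, in dimension at least~$8$; see \cite{BHV}.
\item There is no example in dimension at most~$3$, compact or not. This follows from \cite{Fuj}, geometrization and Scott's core theorem.
\item The other classical source of hyperbolic Kazhdan groups is the spectral criterion on links \cite{BS}. A group satisfying that criterion fixes a point whenever it acts isometrically on a Hadamard manifold \cite{Wang,IN}.
\item There is much more room once singular metrics are allowed. Infinite Kazhdan groups act geometrically on Fuchsian buildings \cite{Cap}. They also embed in hyperbolic fundamental groups of closed aspherical manifolds \cite{Bel1} and of $3$-dimensional pseudomanifolds \cite{MR}.
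\end{itemize}

P.-E.~Caprace \cite{Cap} asks whether a closed negatively curved manifold of dimension $4$, $5$, $6$ or $7$ can have a Kazhdan fundamental group. To my knowledge, it was not even known whether an infinite Kazhdan group can act properly on a negatively pinched Hadamard manifold of one of those dimensions. We show that this happens in all of them. Throughout, metrics are smooth and Riemannian unless cone points are mentioned, and curvature means sectional curvature.

\begin{thm}\label{thm:main}
There is an infinite hyperbolic Kazhdan group $\Gamma$, of cohomological dimension~$2$, such that the following hold for every $n\geq 4$.
\begin{enumerate}[(i)]
\item $\Gamma$ is the fundamental group of a compact negatively curved $n$-manifold with strictly convex boundary. It acts freely and convex cocompactly on a Hadamard $n$-manifold of pinched negative curvature.
\item $\Gamma$ is a quasi-convex subgroup of the fundamental group of a closed negatively curved $n$-manifold.
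\end{enumerate}
\end{thm}

Thus $4$ is the least dimension of a complete negatively curved manifold with an infinite Kazhdan fundamental group. The fundamental groups in (ii) fail the Haagerup property, and act properly on no CAT($0$) cube complex. Closed negatively curved manifolds with that feature were known in dimension at least~$8$, see \cite{NR}. Theorem~\ref{thm:main} does not settle Caprace's question itself: the manifold in (i) has a boundary, and the subgroup in (ii) has infinite index.

In view of the third item above, we need a proof of property~(T) that distinguishes Hilbert spaces from Hadamard manifolds. We also need a way of smoothing the resulting $2$-complex in dimension~$4$. The following class of presentations accommodates both.

Let $\langle A\mid \mathcal R\rangle$ be a finite presentation whose relators are positive cyclic words. Suppose that each relator is written as a product $w_1\cdots w_p$ of non-empty words, called its \textbf{sides}. A \textbf{corner} is a two-letter word consisting of the last letter of a side and the first letter of the next side. The presentation is \textbf{obtuse} if:
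\begin{enumerate}
\item[(O1)] each corner occurs exactly once as a subword in the whole collection of cyclic words $\mathcal R$;
\item[(O2)] for each relator, $|w_1|,\dots,|w_p|$ are the consecutive side lengths of a convex Euclidean polygon with all angles in $(\pi/2,\pi)$.
\end{enumerate}
No restriction is imposed on the overlaps between sides.

\begin{thm}\label{thm:thick}
The presentation complex of an obtuse presentation is homotopy equivalent to a compact negatively curved $4$-manifold with strictly convex boundary.
\end{thm}

The closest precedent that I know is M.~Kapovich's realization of certain even-sided polygons of finite groups as convex cocompact groups in real hyperbolic spaces of large dimension \cite{Kap}; such groups cannot be Kazhdan. In general, singular metrics of nonpositive curvature cannot be smoothed, even on $4$-manifolds \cite{DJL}.

The proofs of Theorems~\ref{thm:main} and~\ref{thm:thick} are organized as follows.
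\begin{itemize}
\item We write down an obtuse presentation of a Kazhdan group, all of whose relators are pentagons. This is Proposition~\ref{prop:T}.
\item The cross-section of a thickened edge of the presentation complex is a $3$-dimensional tree-like manifold, with one exit for each adjacent $2$-cell. We show that the exits can be rearranged at will along the edge without creating positive curvature. This is Proposition~\ref{prop:transition}.
\item We thicken the vertex by modifying a product of two surfaces, then attach the edges and the $2$-cells. This yields a nonpositively curved $4$-manifold with convex boundary, see Proposition~\ref{prop:W}.
\item If the edges are long enough, a small conformal change makes the curvature negative. This is Proposition~\ref{prop:phi}, which completes the proof of Theorem~\ref{thm:thick}.
\item Theorem~\ref{thm:main} is deduced in Section~\ref{sec:var}. Part (ii), and only that part, uses P.~Ontaneda's Riemannian hyperbolization \cite{Ont}.
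\end{itemize}

\section{Pentagons and harmonic cocycles}

We use the following theorem of Mok and Korevaar--Schoen, see \cite[Appendix~A]{Oz}. If a group generated by a finite family $A$ does not have (T), then it has an orthogonal representation $\pi$ on a real Hilbert space $H$ and a non-zero cocycle $b$, with $b(gh)=b(g)+\pi(g)b(h)$, which is \textbf{harmonic}:
$$\sum_{a\in A}\big(b(a)+b(a^{-1})\big)=0.$$
Comparing the energies of a cocycle at different times of a random walk is an idea of Gromov \cite{Gro}, developed in \cite{IKN}. See also \cite{Opp} for a recent use of random walks and harmonic cocycles to prove (T).

Let $n_0<n_1<\dots<n_{33}$ be the sequence
$$8,\ 10,\ 12,\ 16,\ 20,\ 24,\ 32,\ \dots,\ N=2^{14},$$
in which $n_{k+3}=2n_k$. Put $\lambda=N^{-3}$, and take as alphabet the additive group $A=\mathbf F_2^d$, with $d$ large. Choose a subset $S\subset A$ of size $O(d)$ on which every non-trivial character of $A$ has average at most $\lambda$ in absolute value. A random subset works, by Hoeffding's inequality and the union bound; compare \cite{AR}.

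A \textbf{type} is a tuple $(k,s_1,\dots,s_{n_k-1})$ with $1\leq k\leq 33$ and $s_i\in S$. Given a type, write $n=n_k$, $n'=n_{k-1}$, $h=n/2$ and $\ell=n+n'+2$. For each $a_1\in A$ we introduce a relator with five sides
\begin{equation}\label{eq:relator}
(a_1\cdots a_h)\,(a_{h+1}\cdots a_n)\,(a_{n+1})\,(a_{n+2}\cdots a_{\ell-1})\,(a_\ell),
\end{equation}
where $a_{i+1}=a_i+\delta_i$ for $i \bmod \ell$. The differences $\delta_i$ depend only on the type. Inside the sides, they are
$$\delta_i=s_i\quad(1\le i<n,\ i\neq h),\qquad \delta_{n+1+i}=s_i\quad(1\leq i<n').$$
At the first corner we put $\delta_h=s_h+c$, where $c\in A$ depends only on $k$ and $(s_i)_{i\neq h}$. The other four corner differences $\delta_n,\delta_{n+1},\delta_{\ell-1},\delta_\ell$ must satisfy $\sum_i\delta_i=0$.

We require that the corner differences, five for each type, be pairwise distinct and lie outside $S$. This can be arranged for large $d$, since the number of types is polynomial in $d$ while $|A|=2^d$. Indeed, we first choose the translates $c+S$ one at a time, disjoint from $S$ and from each other. Then, for each type in turn, we choose four distinct unused elements with the prescribed sum. Let $\Gamma$ be the group so presented.

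\begin{prop}\label{prop:T}
This presentation is obtuse, and $\Gamma$ has property~(T).
\end{prop}

\begin{proof}
The difference of the two letters of a corner determines the type of the relator and the position within it. The letters themselves then determine $a_1$. This proves (O1).

For (O2), consider a rectangle of base $n'$ and height $1$, surmounted by an isosceles roof with two sides of length $n/2$. Since $1/\sqrt2<3/4\leq n'/n<1$, the angle at the apex is obtuse. So are the angles at the eaves. Tilting the two walls slightly outwards makes the last two angles obtuse as well.

Suppose that $\Gamma$ has a non-zero harmonic cocycle $b$, normalized so that $\E_a\|b(a)\|^2=1$. For every word we have
\begin{equation}\label{eq:expand}
\|b(a_1\cdots a_n)\|^2=\sum_i\|b(a_i)\|^2-2\sum_{i<j}\big\langle b(a_i^{-1}),\pi(a_{i+1}\cdots a_{j-1})b(a_j)\big\rangle .
\end{equation}
Let $\sigma_n^2$ be the expectation of this quantity when the letters are independent and uniform. Put $\mu=\E_a\pi(a)$ and $m=\E_a b(a)=-\E_a b(a^{-1})$. Then
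\begin{align*}
\sigma_n^2&=n+2\sum_{j=0}^{n-2}(n-1-j)\langle m,\mu^jm\rangle\\
&=n+(n-1)\|m\|^2+\E\Big\|\sum_{j=0}^{n-2}\pi(a_1\cdots a_j)m\Big\|^2 .
\end{align*}
Together with the triangle inequality, this gives
\begin{equation}\label{eq:sigma}
\sqrt n\leq\sigma_n\leq n .
\end{equation}

Now let $8\le n\leq N$. Let $a_1$ be uniform, and let the differences $a_{i+1}-a_i$ be independent of each other and of $a_1$, each uniform on some translate of $S$. We claim that
\begin{equation}\label{eq:approx}
\big|\E\|b(a_1\cdots a_n)\|^2-\sigma_n^2\big|\leq 1 .
\end{equation}
Equip $A$ with the uniform probability measure. In $L^2(A;H)$, consider the unit vectors $b^\pm(a)=b(a^{\pm1})$ and the isometry $(\Pi f)(a)=\pi(a)f(a)$. Let $P_i$ be convolution with the law of $a_{i+1}-a_i$. The expectation of the $(i,j)$ inner product in \eqref{eq:expand} is
$$\langle b^-,\,P_i\,\Pi\, P_{i+1}\,\Pi\cdots\Pi\, P_{j-1}b^+\rangle.$$
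For independent letters, each $P_i$ is replaced by the projection onto the constant functions. All these operators are contractions, and $P_i$ is within $\lambda$ of that projection in norm, by the choice of $S$. Each inner product therefore changes by at most $n\lambda$, and the total change is at most $n^3\lambda\leq1$. This proves \eqref{eq:approx}. Since $\sigma_n>2$, the $L^2$-norm of $b(a_1\cdots a_n)$ is within $1/2$ of $\sigma_n$.

Fix $k$, and choose the $s_i$ and $a_1$ uniformly in \eqref{eq:relator}. The claim applies to the product of the first two sides, because $\delta_h$ is uniform on a translate of $S$, with one caveat: that translate depends on the other differences. We deal with this directly. The terms of \eqref{eq:expand} with $j\leq h$ or $i>h$ do not involve $\delta_h$, and are estimated as above. For $i\leq h<j$, condition on $(s_r)_{r\neq h}$. The conditional expectation of the inner product has the displayed form, with $P_h$ the convolution by the uniform measure on $c+S$ and the other $P_r$ translations. Replacing $\delta_h$ by a uniform element of $A$ changes it by at most $\lambda$. After this replacement $c$ no longer appears, and we may average over the $s_r$ and continue as before. So \eqref{eq:approx} holds for the word $a_1\cdots a_{n_k}$. It also holds for the fourth side, which has length $n_{k-1}$.

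The product of the first two sides is the inverse in $\Gamma$ of the product of the last three. The letters $a_{n+1}$ and $a_\ell$ are uniform. The triangle inequality in $L^2$ thus yields
$$\sigma_{n_k}-\tfrac12\leq 1+\big(\sigma_{n_{k-1}}+\tfrac12\big)+1 .$$
Summing over $k$ and using \eqref{eq:sigma}, we obtain $128\leq\sigma_N\leq\sigma_8+99\leq107$, which is absurd.
\end{proof}

The Hilbertian feature exploited here is that a cocycle does not notice the first corner of \eqref{eq:relator}. In the manifold built below, a path does become shorter by turning at that corner.

\section{Books and twists}

A \textbf{block} is a compact nonpositively curved manifold with corners, all of whose faces are convex, meaning that their second fundamental form is nonnegative. A block is locally convex, so its universal cover is CAT($0$) by \cite[Theorem~II.4.1]{BH}. We write $I=[-1,1]$.

We shall repeatedly \textbf{smooth} a cone point of angle $2\pi c>2\pi$ in a flat surface. This means replacing a small disc around it by one with metric $dr^2+f(r)^2d\vartheta^2$, where $f$ is convex, equals $r$ near $0$, and has slope $c$ near the boundary. The curvature is then nonpositive, and negative somewhere.

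Attach unit squares to three alternate sides of a regular Euclidean hexagon of side $1$. Apart from the outer sides of the squares, the boundary consists of three broken lines of length $3$. Attach a rectangle $[0,3]\times[0,\frac12]$ along each of them, and smooth the six cone points symmetrically. The result is a right-angled hexagon $T$ with a dihedral symmetry group of order $6$. It is flat near its boundary and near its three axes of reflection. Its three sides of length $2$ are called \textbf{ports}, as are the corresponding square faces $I^2$ of $T\times I$.

A \textbf{book} is a $3$-dimensional block obtained by gluing copies of $T\times I$ along ports, by isometries, in the pattern of a tree. Its faces are totally geodesic and meet at right angles. The ports that have not been glued are \textbf{free}.

A \textbf{cut} in a book $Z$ is a properly embedded flat rectangle $Q$, disjoint from the free ports, with a neighbourhood isometric to $[-2\delta,2\delta]\times Q$. It gives a decomposition
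$$Z=Z^-\cup([-\delta,\delta]\times Q)\cup Z^+.$$
To \textbf{twist} along the cut is to detach $Z^+$ and glue it back by a rotation preserving $Q$.

\begin{lem}\label{lem:books}
Let $Z$ and $Z'$ be oriented books, with a bijection between their free ports. After finitely many twists, $Z$ becomes isometric to $Z'$ by an orientation-preserving isometry inducing that bijection. All the intermediate manifolds are books.
\end{lem}

\begin{proof}
Quarter-turns along glued ports bring any book to the form $D\times I$, where $D$ is a tree of copies of $T$. Such a book is described by a planar trivalent tree with labelled leaves. A half-turn along a glued port reverses the planar structure on one side of an edge. These half-turns realize every planar structure on a given tree, up to a global reflection.

Consider two adjacent copies of $T$. Their axes of reflection through the common port form a geodesic $\gamma$, and $\gamma\times I$ is a cut. The two half-hexagons on one side of $\gamma$ form a surface which is symmetric under reflection in the common port. Hence the half-turn along $\gamma\times I$ produces a book, in which the subtrees attached to these two half-hexagons have been exchanged. Such exchanges across an edge connect any two trivalent trees with the same labelled leaves.

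Finally, reversing $I$ is an orientation-reversing isometry of $D\times I$ that preserves each port. So orientations can be matched as well.
\end{proof}

Our aim is to realize twists by $4$-dimensional blocks. The key point is the following.

\begin{lem}\label{lem:twist}
Let $Q\subset\R^2$ be a rectangle centred at $0$, let $\theta$ be a rotation preserving $Q$, and let $\delta,\eta>0$. There exist a disc $R$ and a contractible block $B$ mapping onto $R$, with the following properties.
\begin{enumerate}[(i)]
\item $R$ is a right-angled quadrilateral, flat near its boundary. Two opposite edges are geodesics of length $2\delta$. Each of the other two has geodesic curvature $\kappa\geq0$, vanishing near its endpoints, with $\int\kappa\leq\eta$.
\item Over a neighbourhood of $\partial R$, the block $B$ is locally the Riemannian product with $Q$. The monodromy around $\partial R$ is $\theta$.
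\end{enumerate}
\end{lem}

\begin{proof}
\emph{The base.} Take a small $\alpha\leq\eta/4$. Assemble four Euclidean triangles with angles $\frac\pi2+\alpha$, $\alpha$ and $\frac\pi2-2\alpha$ into a rhombus with a central cone point of angle $2\pi+4\alpha$. Smooth the cone point and round off the two obtuse vertices. This gives a lens $\Lambda$, whose two convex sides have total curvature $4\alpha$ each.

Choose a function $\zeta\colon\Lambda\to[0,1]$ on whose support the curvature $K_\Lambda$ is at most $-k<0$, and which equals $1$ near a closed disc $\Delta_1$. Let $\Delta_0$ be a closed disc in the interior of $\Delta_1$. Choose a metric connection on $\Lambda\times\R^2$ whose curvature is supported in the interior of $\Delta_0$, and whose holonomy around $\Delta_0$ is $\theta$. Write $(x,y)$ for the points of $\Lambda\times\R^2$, and $Dy$ for the vertical part of a tangent vector. Consider the metric
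$$g=f^2g_\Lambda+|Dy|^2,\qquad f=1+C\zeta(x)^2|y|^2 ,$$
where $C$ is a large constant.

\emph{Curvature.} We claim that $g$ is nonpositively curved near $y=0$. Horizontal flows act on the fibres by rotations, so the fibres are flat and totally geodesic. Hence the components of the curvature tensor with at least three vertical entries vanish. Write a bivector as $\xi=\xi_0+\xi_1+\xi_2$, according to the number of vertical factors. Let $\Rm(\xi)$ be the quadratic form that gives the curvature on unit decomposable bivectors. Then $\xi_2$ enters $\Rm$ only through its product with $\xi_0$.

Outside the interior of $\Delta_0$, we have $g=f^2g_\Lambda+|dy|^2$ in a local parallel frame. The surfaces $y=\mathrm{const}$ are umbilic, with a parallel normal frame, so the $\xi_0\xi_2$ term vanishes. By the Codazzi equation, the coefficients of the $\xi_0\xi_1$ term are bounded by a multiple of $|\nabla_x\nabla_y\log f|=O(\zeta|y|)$. Thus, over the support of $\zeta$,
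$$\Rm(\xi)=\big(K_\Lambda+O(|y|^2)\big)|\xi_0|^2-\frac{2C\zeta^2}{f}|\xi_1|^2+O(\zeta|y|)\,|\xi_0||\xi_1| ,$$
which is nonpositive for small $|y|$. Off the support of $\zeta$, the metric is locally a product.

Over $\Delta_0$ we have $\zeta=1$. Along $y=0$, the symmetry $y\mapsto-y$ kills the $\xi_0\xi_1$ term, and $C$ contributes exactly $-2C|\xi_1|^2$ to $\Rm$. By continuity, there is a constant $M$ independent of $C$ such that
$$\Rm(\xi)\leq-\tfrac k2|\xi_0|^2-(2C-M)|\xi_1|^2+M|\xi_0||\xi_2|$$
whenever $|y|$ is small enough in terms of $C$. If $\xi$ is decomposable, the relation $\xi\wedge\xi=0$ gives $|\xi_0||\xi_2|=|\det\xi_1|\leq\frac12|\xi_1|^2$. The claim follows for $C\geq M$.

\emph{Convexity.} Since $\theta$ preserves $Q$, there is a parallel family of copies $Q_x$ of $Q$ over $\Lambda\setminus\Delta_0$. Choose a smooth function $r>0$ on $\Lambda$ which is less than the inradius of $Q$ near $\Delta_0$, and greater than the circumradius of $Q$ outside the interior of $\Delta_1$. Arrange that the half-sides and the half-diagonal of $Q$ are regular values of $r$. For small $\varepsilon$, let
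$$B_0=\{(x,y)\;:\; |y|\leq\varepsilon r(x),\ \text{ and }\ y\in\varepsilon Q_x\text{ if }x\notin\Delta_0\}.$$
This is a contractible manifold with corners. The faces coming from the sides of $Q_x$ are convex, because the outward derivative of $f$ is nonnegative.

The remaining face $|y|=\varepsilon r(x)$ lies over $\Delta_1$. Let $g_H$ be the horizontal part of $g$, and $\nu$ the unit angular $1$-form. On that face,
$$\Hess\big(|y|-\varepsilon r\big)\geq\frac{2C|y|}{f}\,g_H+\frac{\nu^2}{|y|}-\varepsilon M'g .$$
Here $M'$ can be taken independent of $C$ when $\varepsilon$ is small, since the Hessian of $r$ along $y=0$ is its Hessian on $\Lambda$. The radial component of a vector tangent to the face is $O(\varepsilon)$ times its horizontal component. So the face is convex if $C\min r\geq M'$ and $\varepsilon$ is small. Hence $B_0$ is a block.

\emph{The ends.} Multiply all lengths by $1/\varepsilon$, so that the fibre near $\partial\Lambda$ becomes $Q$. Cut off each tip of the lens where its width is $\delta$, and attach a rectangle of width $\delta$ there. Along each of the two long sides, attach a flat collar
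$$(1+\kappa(s)t)^2ds^2+dt^2,\qquad 0\leq t\leq\delta/2,$$
where $\kappa$ is the curvature of the smooth part of the side. The four reflex corners become cone points of angle $2\pi+\alpha$, which we smooth. This is $R$. All these changes occur where $B_0$ is locally a product with $Q$, and we carry them out on that product to obtain $B$.
\end{proof}

Let $Z$ and $Z'$ be books with a bijection between their free ports. An \textbf{$\eta$-transition} from $Z$ to $Z'$ is a contractible $4$-dimensional block having $Z$ and $Z'$ as disjoint faces with product collars, and in which corresponding free ports are joined by faces called \textbf{tracks}. Each track is required to have a neighbourhood of the form $[0,l]\times(-\delta,0]\times I^2$, with metric
\begin{equation}\label{eq:track}
(1+\kappa(s)t)^2ds^2+dt^2+|dy|^2,
\end{equation}
where $\kappa\geq0$ vanishes near $0$ and $l$, and $\int\kappa\leq\eta$. The length $l$ may depend on the track.

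\begin{prop}\label{prop:transition}
In the situation of Lemma~\ref{lem:books}, there is an $\eta$-transition from $Z$ to $Z'$, compatible with the orientations, for every $\eta>0$.
\end{prop}

\begin{proof}
Transitions can be concatenated, so it suffices to treat a single twist, by $\theta$ along $Q$.

Let $\beta_0$ be the distance in $Z^+$ from its face $Q$. By reflecting in the other faces, we embed $Z^+$ as a convex subset of a simply connected, complete, nonpositively curved manifold with totally geodesic boundary. There $\beta_0$ is the distance from a boundary component. So $\beta_0$ is smooth and convex, and its outward derivative is nonnegative on all faces other than $Q$.

In a collar $[-\delta',0]\times I^2$ of each free port of $Z^+$, replace $\beta_0$ by a regularized maximum of $\beta_0$ and an affine function $c_1t+c_2$. We take this function smaller than $\beta_0$ at $t=-\delta'$ and larger at $t=0$, with $c_1>0$. The resulting function $\beta$ keeps the properties just listed. It equals the normal coordinate near $Q$, and $c_1t+c_2$ near each free port. Define $\beta$ on $Z^-$ in the same way.

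Take $B$ from Lemma~\ref{lem:twist}. Let $\kappa^\pm\colon[0,l^\pm]\to[0,\infty)$ be the curvatures of the two convex edges of $R$. Equip $Z^\pm\times[0,l^\pm]$ with the metric
$$g_{Z^\pm}+J^2ds^2,\qquad J=1+\kappa^\pm(s)\beta .$$
As for an ordinary warped product \cite{BO}, the slices $s=\mathrm{const}$ are totally geodesic. The curvature operator is the direct sum of that of $Z^\pm$ and of $-J^{-1}\Hess_{Z^\pm}J$; derivatives in $s$ do not appear. So the curvature is nonpositive. The faces other than $Q\times[0,l^\pm]$ are convex, since $J$ has nonnegative outward derivative there.

Near $Q\times[0,l^\pm]$, the metric continues the Fermi coordinate expression of the metric of $B$. Gluing both pieces to $B$ therefore gives a block. Its ends are $Z$ and the twisted book, by Lemma~\ref{lem:twist}(ii). Near a free port, the metric takes the form \eqref{eq:track} after reparametrizing $s$, with total curvature $c_1\int\kappa^\pm$. Since $c_1$ was chosen before $B$, this can be made as small as we wish.
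\end{proof}

\section{Obtuse polygons and nonpositive curvature}

Let $\langle A\mid\mathcal R\rangle$ be an obtuse presentation. We may assume that $|A|\geq2$, since otherwise there is no relator. We construct a block $W=W(L)$ depending on a large parameter $L$.

\subsection*{The vertex}
Let $D$ be a tree of copies of $T$ whose free ports are indexed by $A\cup\{*\}$. Give each free port a flat collar $[0,\delta]\times I$. In $D\times D$, call $(\text{port }a)\times D$ the \textbf{terminal face} of $a$, and $D\times(\text{port }a)$ the \textbf{initial face} of $a$.

The product of the collars of the ports $a$ and $a'$ has the form $\Sigma_{aa'}\times I^2$, where $\Sigma_{aa'}=[0,\delta]^2$. Two adjacent sides of this square are attached to the rest of $D\times D$. The other two lie in the terminal face of $a$ and in the initial face of $a'$, respectively.

If $aa'$ is a corner, we keep $\Sigma_{aa'}$. Otherwise we replace it by a right-angled pentagon with sides of length $\delta$, made of five squares around a smoothed cone point. The new fifth side separates the terminal face from the initial face. If $aa'$ occurs $q\geq2$ times in $\mathcal R$, we also take a book $Z_{aa'}$ with $q+1$ free ports, and attach $[0,\delta]\times Z_{aa'}$ to $(\text{fifth side})\times I^2$ along one of them.

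The result is a contractible block $V$, whose terminal and initial faces are books. Each of the two books of a letter $a$ has one free port for each occurrence of $a$ in $\mathcal R$, together with some unused free ports. By attaching further books to the pentagons of $a*$ and $*a$, we give these two books the same number of free ports. If $aa'$ is a corner, the two relevant ports coincide. Otherwise, we assign to each occurrence of $aa'$ its own flat track $[0,\delta]\times I^2$, joining a terminal port of $a$ to an initial port of $a'$.

\subsection*{The edges}
For each $a\in A$, match the free ports of its two books so that occurrences of $a$ correspond. Take an $\eta$-transition between these books, and extend it at each end by a product of length $L/2$. Attach it to the two faces of $V$, respecting orientations. Denote by $W_1$ the union of $V$ and these edges. It is homotopy equivalent to a rose with petals indexed by $A$.

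For each relator, the tracks of its letters and of its consecutive pairs fit together into an $I^2$-bundle over a circle, contained in $\partial W_1$. This circle spells the relator. As $W_1$ is orientable, the monodromy of the bundle is a rotation of $I^2$. We make it trivial by including in one transition an additional twist, along a cut parallel to the relevant free port. This does not affect the monodromy for the other relators.

The sequences of twists are now fixed. We shall fix a small $\eta$ next, and then let $L$ be large.

\subsection*{The $2$-cells}
Consider a relator $w_1\cdots w_p$. The tracks along $w_i$ form a single track, of length $l_i=|w_i|L+O(1)$. Its curvature $\kappa_i$ satisfies $\int\kappa_i\leq|w_i|\eta$. Consider the flat strips
$$[0,l_i]\times[0,1],\qquad (1+\kappa_i(s)t)^2ds^2+dt^2 .$$
Overlap consecutive strips at right angles, in unit squares, to form an annulus. Its inner boundary consists of $p$ arcs, which we regard as plane curves.

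If $\eta$ is small and $L$ is large, these arcs are nearly straight, and their chords have lengths close to $|w_i|L$ in ratio. Condition (O2) is open in the side lengths, as one sees by triangulating the polygon from a vertex. So the chords are the sides of a convex polygon whose angles are close to those given by (O2). Replace each chord by its arc, bulging inwards. For small $\eta$ we obtain a plane disc whose angles still exceed $\pi/2$.

Glue this disc into the annulus. The metric is smooth along the arcs. At each of the $p$ inner corners, the total angle exceeds $3\pi/2+\pi/2$; we smooth these cone points within radius $1/10$. This gives a nonpositively curved right-angled polygon $F$.

We next make the curvature of $F$ negative away from its boundary. Choose a smooth closed disc $\Omega$ which contains all points at distance at least $3/4$ from $\partial F$, and no point at distance less than $1/2$. Let $u\geq0$ be a function on $\Omega$ that vanishes exactly on $\partial\Omega$ and has a single critical point, placed where the curvature is negative. For large $\tau$, the function $\psi=e^{-\tau/u}$, extended by zero, satisfies
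$$\Delta\psi=\psi\,\Big[\Big(\frac{\tau^2}{u^4}-\frac{2\tau}{u^3}\Big)|\nabla u|^2+\frac{\tau}{u^2}\Delta u\Big]>0$$
in the interior of $\Omega$, outside a small negatively curved disc. Multiply the metric by $e^{2c\psi}$, with $c>0$ so small that this factor is at most $2$ and the small disc stays negatively curved. The curvature is then negative throughout the interior of $\Omega$.

Finally, for each relator, attach $F\times I^2$ to $W_1$ along $\partial F\times I^2$. Call the result $W$.

\begin{prop}\label{prop:W}
For all large $L$, the manifold $W$ is a block, homotopy equivalent to the presentation complex.
\end{prop}

\begin{proof}
Along each track, the metrics match by \eqref{eq:track}. At a corner $aa'$ four right angles meet: those of $\Sigma_{aa'}$, of the edges $a$ and $a'$, and of $F$. By (O1), exactly one corner of one $2$-cell is attached there. So the metric is smooth. The faces $F\times\partial I^2$ are totally geodesic, and they continue the adjacent faces of $W_1$. All the other faces, including the unused tracks, are convex by construction. The homotopy type is clear.
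\end{proof}

\section{The conformal criterion for negative curvature}

For a tangent $2$-plane $P$, let $\tr_P\Hess\varphi$ be the trace of the Hessian of $\varphi$ restricted to $P$. Functions for which this is always nonnegative are known as $2$-plurisubharmonic, see \cite{HL}.

\begin{lem}\label{lem:conformal}
Suppose that a block $(W,g)$ carries a smooth function $\varphi$ such that $\tr_P\Hess\varphi>0$ for every plane $P$ of zero curvature, and whose outward derivative is positive on every face. Then $W$, with its corners rounded off, has a negatively curved metric with strictly convex boundary.
\end{lem}

\begin{proof}
The curvature $K_c$ of $e^{2c\varphi}g$ satisfies
\begin{equation}\label{eq:conformal}
e^{2c\varphi}K_c(P)=K(P)-c\,\tr_P\Hess\varphi-c^2|(\nabla\varphi)^\perp|^2,
\end{equation}
where $\perp$ denotes the component normal to $P$. By compactness, $K_c<0$ for small $c>0$. Up to a positive factor, the second fundamental form of a face increases by $c\,(\partial_{\mathrm{out}}\varphi)g$, so all faces become strictly convex. We round off the corners by taking a regularized maximum of strictly convex defining functions.
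\end{proof}

\begin{prop}\label{prop:phi}
For $L$ large, the block $W(L)$ carries a function as in Lemma~\ref{lem:conformal}.
\end{prop}

\begin{proof}
Call a point \textbf{far} if it lies in some $F\times I^2$, at distance more than $2$ from $\partial F\times I^2$. Call it \textbf{near} otherwise. The constants $\rho,C_1,C_2,C_3$ below are independent of $L$.

\emph{The far part.} On each $F\times I^2$ put $\varphi_1=\chi(x)|y|^2$, where $\chi\geq0$ vanishes near $\partial F$ and equals $1$ at distance at least $1/2$ from $\partial F$. Extend $\varphi_1$ by zero. The local geometry of that collar does not depend on $L$, so we may assume that $\tr_P\Hess\varphi_1\geq-C_1$ everywhere. At a far point, $F$ is negatively curved. Hence a plane $P$ of zero curvature there contains a vector tangent to $I^2$, and $\tr_P\Hess\varphi_1\geq2$. The outward derivative of $\varphi_1$ is nonnegative, and positive at far points.

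\emph{A net of linear growth.} Let $X$ be a finite set of interior points, consisting of one point of $V$ and a row of points at unit spacing along each of the products of length $L/2$. Every near point is within some distance $\rho$ of $X$. Let $\widetilde X$ be the preimage of $X$ in the universal cover $\widetilde W$. We claim that
\begin{equation}\label{eq:growth}
\text{a ball of radius $r\in[1,L/C_2]$ contains at most $C_2r$ points of $\widetilde X$.}
\end{equation}
Collapsing $V$ and the transitions defines a $1$-Lipschitz map from $W_1$ onto the rose with petals of length $L$. Each $F$ is uniformly bi-Lipschitz to a fixed polygon scaled by $L$. So for a fixed $c>0$, this map extends to a uniformly Lipschitz homotopy equivalence from a neighbourhood $U$ of $W_1$ onto the rose, where $U$ contains the $cL$-neighbourhood of $W_1$.

A ball of radius $2r<cL$ about a point of $\widetilde X$ is convex, hence simply connected. It therefore embeds in the universal cover of $U$. Its image in the universal cover of the rose has diameter $O(r)$. When that diameter is less than $L$, only $O(r)$ lifts of points of $X$ lie over this image. This proves \eqref{eq:growth}.

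\emph{The near part.} Let $r_0>\rho+1$. Choose a smooth function $v\colon[0,\infty)\to[0,(\rho+1)^2]$ such that:
\begin{itemize}
\item $v(r)=r^2$ on $[0,\rho]$, and $v$ is nondecreasing on $[0,r_0]$;
\item $v=0$ on $[2r_0,\infty)$, and $v'\geq-2(\rho+1)^2/r_0$ everywhere.
\end{itemize}
Put $u(r)=-\int_r^\infty v(s)\,ds/s$. Let $r$ be the distance from an interior point of $\widetilde W$. The function $u(r)$ is smooth, and the comparison inequality $\Hess r\geq(g-dr^2)/r$ gives
$$\tr_P\Hess u(r)\geq\min\Big(\frac{2u'}{r},\,u''+\frac{u'}r\Big)=\min\Big(\frac{2v}{r^2},\frac{v'}{r}\Big).$$
This lower bound equals $2$ for $r\leq\rho$, and is nowhere less than $-2(\rho+1)^2/r_0^2$.

The locally finite sum
$$\varphi_2=\sum_{p\in\widetilde X}u\big(d(p,\cdot)\big)$$
descends to $W$. If $L\geq2C_2r_0$, then at most $2C_2r_0$ terms contribute at any point, by \eqref{eq:growth}. Hence $\tr_P\Hess\varphi_2\geq-C_3/r_0$ everywhere, and $\tr_P\Hess\varphi_2\geq2-C_3/r_0$ at near points.

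By convexity, a geodesic from an interior point to a boundary point crosses outwards every face through its endpoint. So the outward derivative of $\varphi_2$ is nonnegative, and positive at near points.

\emph{Conclusion.} Put $M=C_1+1$. Choose $r_0\geq MC_3$, and then $L\geq2C_2r_0$. For $\varphi=\varphi_1+M\varphi_2$, we have $\tr_P\Hess\varphi\geq1$ for all planes at near points, and for all planes of zero curvature at far points. The outward derivative of $\varphi$ is positive on every face.
\end{proof}

Theorem~\ref{thm:thick} follows from Proposition~\ref{prop:W}, Proposition~\ref{prop:phi} and Lemma~\ref{lem:conformal}.

\section{Closed manifolds and other variations}\label{sec:var}

We use the following form of Riemannian hyperbolization. It is established in the proof of Theorem~A of \cite[\S11]{Ont}, where $B$ is taken almost flat so that the collar can be continued into a cusp. Its validity for general $B$ is recorded and used in \cite{Bel2,NP}.

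\begin{thm}[Ontaneda]\label{thm:Ont}
Let $(B,g_B)$ be a closed connected Riemannian manifold that bounds a compact manifold. Assume that $\dim B\leq4$, or that the Whitehead group of $\pi_1(B)$ vanishes. Then, for arbitrarily large $r_0$, there is a compact negatively curved manifold with boundary $B$ having a collar isometric to $[r_0,r_0+1)\times B$ with the metric $dr^2+e^{2r}g_B$.
\end{thm}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\Gamma$ be the Kazhdan group of Proposition~\ref{prop:T}, and let $W^4$ be the manifold given by Theorem~\ref{thm:thick}. Since $W^4$ is compact, negatively curved and has convex boundary, it is aspherical and $\Gamma$ is torsion-free and hyperbolic. The presentation complex is thus a classifying space for $\Gamma$. Its Euler characteristic $1-|A|+|\mathcal R|$ exceeds $1$, so $\Gamma$ is infinite, of cohomological dimension~$2$.

For $n>4$, consider the block $W^4\times I^{n-4}$. Every plane of zero curvature contains a vector tangent to the cube. Let $z$ be the coordinate on the cube, and let $\psi$ be a function on $W^4$ with positive outward derivative. Lemma~\ref{lem:conformal} applies to $|z|^2+c\psi$ for small $c>0$. This gives the required compact manifold $W^n$.

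Let $x$ be the distance from $B=\partial W^n$, and let $g_B$ be the induced metric on $B$. The function $-x$ is convex on some collar $\{x\leq x_0\}$. For large $k$, there is a smooth convex nonincreasing function $\varphi(x)$ which vanishes for $x\geq x_0$ and equals $-\log(kx)$ near $0$. By \eqref{eq:conformal}, the metric $e^{2\varphi}g$ on the interior of $W^n$ is negatively curved. It is complete, its curvature tends to $-k^2$ at infinity, and the compact set $\{x\geq x_0\}$ is locally convex. This proves (i).

Now interpolate from $g$ to $dx^2+g_B$ over $x_1\leq x\leq2x_1$, using a fixed cut-off function of $x/x_1$, and keep the conformal factor. As $x_1\to0$, the curvature on $\{x\leq2x_1\}$ tends uniformly to $-k^2$. After rescaling, we obtain a complete negatively curved manifold whose end has the metric $dr^2+e^{2r}g_B$, where $r=-\log x$.

The boundary $B$ is connected, because $W^n$ has the homotopy type of a $2$-complex. If $\dim B\geq5$, then $B=\partial(W^4\times I^{n-4})$ has fundamental group $\Gamma$, whose Whitehead group vanishes by \cite{BLR}. So we may truncate the end and close it up using Theorem~\ref{thm:Ont}. The resulting closed negatively curved manifold contains $\{x\geq x_0\}$ as a compact locally convex subset. Hence $\Gamma$ embeds as a quasi-convex subgroup of its fundamental group. This proves (ii).
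\end{proof}

Obtuse presentations leave ample room for further relators. As an illustration, we give a Riemannian version of the Rips construction with Kazhdan kernel, which is due to Y.~Ollivier and D.~Wise \cite{OW} in the setting of hyperbolic groups.

\begin{prop}\label{prop:Rips}
Every finitely presented group $G$ is the quotient of $\pi_1(W)$ by a normal Kazhdan subgroup, for some compact negatively curved $4$-manifold $W$ with strictly convex boundary.
\end{prop}

\begin{proof}
Present $G$ by positive relators, on an alphabet $Y$ with an involution $y\mapsto\bar y$ such that all the words $y\bar y$ are relators. Start from the presentation of $\Gamma$ in Proposition~\ref{prop:T}, and add the generators $Y$. For each word $w$ which is either a relator of $G$ or of the form $ya\bar y$, with $y\in Y$ and $a\in A$, add a relator
$$(a_0\,w\,a_1)(a_2)\cdots(a_p),\qquad a_i\in A .$$
If $p$ is large in terms of the presentation of $G$, then (O2) holds, with a polygon inscribed in a circle.

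We choose the new relators one at a time. At each stage, the number of pairs in $A^2$ already used is at most $|A|$ times a polynomial in $d$. So, for large $d$, a random choice of the $a_i$ makes the new corners distinct and unused. This ensures (O1), and Theorem~\ref{thm:thick} applies.

The subgroup generated by $A$ is normal, with quotient $G$. It is a quotient of $\Gamma$, so it has property~(T).
\end{proof}

\end{document}
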